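\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\spt}{spt}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}

\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\title{Stable constant mean curvature surfaces of large genus\\
bounded by convex plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that there are strictly convex plane curves, as close to a circle as
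one wishes, which bound embedded stable constant mean curvature surfaces of
arbitrarily large genus. These surfaces locally minimize area for their boundary
and their volume. The mean curvature is fixed and the area stays bounded. The
proof minimizes area near the union of a sphere and a spherical cap, and studies
the asymptotic behaviour of the minimizers.
\end{abstract}

\section*{Introduction}

A soap bubble attached to a wire is a surface of constant mean curvature $H$, or
$H$-surface, with prescribed boundary. The bubbles that can be observed are
\emph{stable}. For a compact $H$-surface $M$ with second fundamental form
$\mathrm{II}$, this means that
\begin{equation*}
\int_M |\nabla w|^2-|\mathrm{II}|^2w^2\ge 0\quad\text{whenever}\quad
w|_{\partial M}=0\ \text{ and }\ \int_M w=0.
\tag{S}\label{stab}
\end{equation*}

A basic question is how far the boundary determines the surface. For graphs over
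a bounded domain, the maximum principle gives uniqueness. L.~Mazet \cite{Ma}
proved that uniqueness persists for the graphs of P.~Collin and R.~L\'opez over
a strip, whose boundary data may be unbounded. Graphs are stable, but most
bubbles are not graphs, and much less is known about them. Even their topology
is not understood when the boundary is a convex plane curve.

The known results suggest that such a bubble should be a disk. It is a graph if
its volume is small \cite{LM}. It is a disk if it is embedded, lies on one side
of the plane and has large volume \cite{RR}. F.~Brito, R.~Sa Earp, W.~Meeks and
H.~Rosenberg \cite{BEMR} asked whether the assumption on the volume can be
dropped there. When the boundary is a circle, a well-known conjecture says that
the only stable surfaces are the flat disk and the spherical caps
\cite[Conjecture~3]{Lo}. This is known in genus zero \cite{ALP}, so what remains
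is to control the genus; D.~Maximo and I.~Nunes report in \cite{MN} that their
work began as an attempt to bound it. In neighbouring problems, stability does
bound the genus. This is the case for closed surfaces \cite{BdC} and for
surfaces with free boundary in a convex body \cite{RV}.

In this paper we show that no such bound exists for convex plane curves, even in
an arbitrarily small neighbourhood of a circle. Put
$$
H_*=2\sqrt{3\sqrt2-4}=0.985\ldots
$$
and recall that the unit circle bounds $H$-surfaces only for $|H|\le1$.

\begin{thm*}
Let $0<H<H_*$ and let $g$ be an integer. Every $C^\infty$ neighbourhood of the
unit circle of the plane $\{z=0\}$ contains a strictly convex analytic curve of
this plane which bounds a compact, connected, embedded, stable $H$-surface of
genus at least $g$. This surface locally minimizes area for its boundary and its
volume, and it lies in $\{z>-H\}$.
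\end{thm*}

To our knowledge, no stable $H$-surface of positive genus with convex planar
boundary was known before. The theorem does not decide the conjecture for the
exact circle, nor the question of \cite{BEMR}, since our surfaces cross the
plane. It shows that the expected answers to both are destroyed by arbitrarily
small changes in the hypotheses. The circle cannot be replaced by nearby convex
curves, and the half-space $\{z\ge0\}$ cannot be replaced by $\{z>-\eta\}$ for
any $\eta>0$.

The idea is as follows. Take a sphere of radius $1/H$ through the circle,
together with a second copy of the small cap that the circle cuts from it. This
is a degenerate $H$-surface bounded by the circle, in which the sphere is free
to move. Now make the wire oscillate. Where the wire is outside the sphere, area
is saved by attaching it to the outer of the two copies of the cap. Where it is
inside, area is saved by attaching it to the inner one. The remaining copy
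continues into the rest of the sphere. These exchanges create the handles. If
the oscillation is fast, they save so much area that the sphere can no longer
leave the wire, and this gives stability.

There are two steps. First we prove this pinning effect for a limit problem on
the sphere. Its unknown has two values on one side of the circle and one value
on the other. Such objects come from the boundary regularity theory of R.~Hardt
and L.~Simon \cite{HS}; they are the $(Q-\frac12)$-valued functions of
\cite{DDHM}, with $Q=2$. Then we transfer the result to integral currents, and
we get smooth surfaces from the regularity theorem of F.~Duzaar and K.~Steffen
\cite{DS}.

Section~\ref{sec:known} recalls the earlier results and gives the precise form
of our theorem. Section~\ref{sec:prelim} treats the limit problem. We construct
the surfaces in Section~\ref{sec:exist} and estimate their genus in
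Section~\ref{sec:genus}.

\section{Earlier results and the main statement}\label{sec:known}

\subsection{Surfaces with convex boundary}

All surfaces are oriented, and smooth up to the boundary. The mean curvature is
normalized so that the unit sphere has $H=1$. The two results closest to ours
are the following.

\begin{thm*}[L.~Al\'ias, R.~L\'opez, B.~Palmer, \cite{ALP}]
A stable immersed $H$-disk bounded by a circle is a flat disk or a spherical
cap.
\end{thm*}

J.~Espinar \cite{Es} and, independently, D.~Maximo and I.~Nunes \cite{MN} have
recently removed the stability assumption. N.~Kapouleas \cite{Ka} had
constructed $H$-surfaces of every genus $g\ge3$ bounded by a circle. His
surfaces are obtained by gluing many spheres and have self-intersections.

\begin{thm*}[A.~Ros, H.~Rosenberg, \cite{RR}]
Let $\Gamma$ be a strictly convex curve in $\{z=0\}$. If $H>0$ is small enough,
depending on $\Gamma$, every compact embedded $H$-surface in $\{z\ge0\}$ with
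boundary $\Gamma$ is a disk.
\end{thm*}

Here is our result in its precise form. The notion of local minimizer is defined
in the next subsection.

\begin{thm}\label{main}
Let $0<H<H_*$. There are $c>0$ and $m_0$ such that, for every integer
$m\ge m_0$ and every $\eta>0$, there is $\epsilon_0>0$ with the following
property. Let $0<\epsilon<\epsilon_0$ and let $b$ be a smooth $2\pi$-periodic
function with $\|b-\cos m\theta\|_{C^1}<\epsilon_0$. Then the plane curve with
polar equation
$$
r=1+\epsilon\, b(\theta)
$$
bounds a compact connected embedded surface $M$ such that:
\begin{enumerate}
\item $M$ has constant mean curvature, which lies in $(H-\eta,H+\eta)$.
\item $M$ is a local minimizer of area for its boundary and its volume. In
particular it is stable.
\item The genus of $M$ is at least $cm$.
\item $M$ lies within distance $\eta$ of a sphere of radius $1/H$ containing the
unit circle, and its area is less than $6\pi/H^2$.
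\end{enumerate}
\end{thm}

So the curves concerned contain an open set, and they need no symmetry. To get
the theorem of the introduction, take $m$ large, $b=\cos m\theta$, and then
$\eta$ and $\epsilon$ small. The curve is analytic, strictly convex and
$C^\infty$ close to the circle. A dilation with ratio close to $1$ makes the
mean curvature equal to $H$. Finally, the small cap has height
$(1-\sqrt{1-H^2})/H<H$, and a reflection puts it below the plane.

\subsection{Currents and their regularity}

We use integral $2$-currents $T$ with compact support in $\R^3$, for which we
refer to \cite{Si}. We write $\|T\|$ for the area measure, $\Mass(T)$ for the
mass and $\nu$ for the unit normal, and we put
$$
\Vol(T)=\frac13\int \langle x,\nu\rangle\,\dd\|T\|.
$$
An integral $3$-current is identified with an integer-valued $BV$ function $R$
with compact support. Every $2$-cycle is $\partial R$ for a unique $R$, and
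$\Vol(T+\partial R)=\Vol(T)+\int R$.

We call $T$ a \emph{local minimizer of area for its boundary and its volume} if
$\Mass(T)\le\Mass(T+\partial R)$ whenever $R$ is supported in a fixed
neighbourhood of $\spt T$, $\int R=0$ and $\int|R|$ is small enough. The
competitors include all small smooth deformations that keep the boundary and the
volume. So a smooth embedded local minimizer satisfies \eqref{stab}.

We need the following regularity theorem. Its boundary part is due to Hardt and
Simon \cite{HS} when $H=0$. For the interior part, see also \cite{Du}.

\begin{thm*}[F.~Duzaar, K.~Steffen, \cite{DS}]
Let $\Gamma$ be a smooth oriented Jordan curve, $T$ an integral current with
$\partial T=\Gamma$, and $H\in\R$. Let $x\in\spt T$, and assume that there is a
ball $B$ centred at $x$ such that
\begin{equation}\label{Hmin}
\Mass(T)\le \Mass(T+\partial R)-2H\int R
\quad\text{for every $R$ supported in $B$.}
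\end{equation}
Then, near $x$, $\spt T$ is an embedded $C^{1,\alpha}$ surface for some
$\alpha>0$. It has no boundary if $x\notin\Gamma$. If $x\in\Gamma$, one of the
following holds near $x$.
\begin{enumerate}
\item The surface has boundary $\Gamma$ and $T$ has multiplicity $1$.
\item The surface has no boundary and contains $\Gamma$. For one of its
orientations, $T$ has multiplicities $k\ge2$ and $k-1$ on the two sides of
$\Gamma$.
\end{enumerate}
\end{thm*}

\section{Preliminaries}\label{sec:prelim}

From now on we rescale so that the sphere has radius $1$. The circle then has
radius $\rho=H$. Put $\kappa=\sqrt{1-\rho^2}$. The condition $H<H_*$ becomes
\begin{equation}\label{kappa}
\kappa>3-2\sqrt2.
\end{equation}

\subsection{The sphere and its caps}

Let $S$ be the unit sphere centred at the origin, and let $\theta$ be the
longitude. The circle $\Gamma_0=S\cap\{z=\kappa\}$ separates the small cap
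$S_+=S\cap\{z>\kappa\}$ from the large cap $S_-=S\cap\{z<\kappa\}$. Let $X$ be
the disjoint union of $S_-$ and two copies of $S_+$. Its area satisfies
$|X|<6\pi$. A function on $X$ is a triple $u=(u_0,u_1,u_2)$, where $u_0$ is
defined on $S_-$ and $u_1,u_2$ are defined on $S_+$. We write $\|u\|$ for its
norm in $L^2(X)$. For $\Lambda>0$, put
$$
Q(u)=\frac12\int_X|\nabla u|^2-\int_Xu^2+\Lambda\Big(\int_Xu\Big)^2 .
$$

The first lemma says that the three caps are stable under one common volume
constraint, provided they are all attached to the circle.

\begin{lem}\label{coercive}
There are $\Lambda>0$ and $c_0>0$ such that $Q(w)\ge c_0\|w\|^2$ for every
$w\in H^1_0(X)$.
\end{lem}

\begin{proof}
Let $q(w)=\int_X|\nabla w|^2-2w^2$. The first Dirichlet eigenvalue of a
hemisphere and the second eigenvalue of $S$ are both $2$. Strict domain
monotonicity gives
$$
\lambda_1(S_+)>2,\qquad \lambda_1(S_-)<2<\lambda_2(S_-).
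$$
So there is no $2$-dimensional subspace of $H^1_0(X)$ on which $q\le0$.

The function $\psi=1-z/\kappa$ belongs to $H^1_0(X)$ and satisfies
$\Delta\psi+2\psi=2$. Hence $q(\psi,w)=-2\int_Xw$ for all $w\in H^1_0(X)$. By
\eqref{kappa},
$$
a:=\int_X\psi=\int_S\psi+\int_{S_+}\psi
=\frac{\pi}{\kappa}(6\kappa-\kappa^2-1)>0 .
$$
So $q(\psi)=-2a<0$, and the functions with zero integral are $q$-orthogonal to
$\psi$. Therefore $q$ is positive definite on these functions. By Rellich's
theorem, it is bounded below on them by a positive multiple of $\|\cdot\|^2$.
Take $\Lambda=2/a$. If $w=w'+s\psi$ with $\int_Xw'=0$, then
$Q(w)=\frac12q(w')+as^2$, and the lemma follows.
\end{proof}

The constants $\Lambda$ and $c_0$ are now fixed. They depend only on $H$.

\subsection{An energy on the circle}

We identify $\Gamma_0$ with $\R/2\pi\mathbb{Z}$ by $\theta$, and $|\cdot|$
denotes the measure $\dd\theta$. Let $f\in H^{1/2}(\Gamma_0)$. By stereographic
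projection, the Dirichlet integral of the harmonic extension of $f$ to either
cap is the Douglas integral
$$
[f]^2=\iint (f(\theta)-f(\theta'))^2\,k\ \dd\theta\,\dd\theta',\qquad
k=\frac{1}{8\pi\sin^2\frac{\theta-\theta'}2}.
$$
If $d\in(0,\pi]$ is the angular distance from $\theta$ to $\theta'$, then
\begin{equation}\label{kernel}
\frac1{2\pi d^2}\le k\le\frac{\pi}{8d^2}.
\end{equation}

We write $\vee$ and $\wedge$ for the maximum and the minimum, and
$s^\pm=(\pm s)\vee0$. For a function $e$ on $\Gamma_0$, put
$$
G(e)=2\iint \big(e(\theta)e(\theta')\big)^-\,k\ \dd\theta\,\dd\theta'\ \ge0 .
$$
Expanding the squares under the integral gives
\begin{equation}\label{lattice}
[f_1\vee f_2]^2+[f_1\wedge f_2]^2=[f_1]^2+[f_2]^2-G(f_1-f_2).
\end{equation}

Let $\phi(\theta)=\cos m\theta$. The energy we need is
\begin{equation}\label{defJ}
J(f)=[f]^2+[f\vee\phi]^2+[f\wedge\phi]^2=[\phi]^2+2[f]^2-G(f-\phi).
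\end{equation}
Here $f$ will be the height of the large cap along the wire, and $\phi$ the
height of the wire. The term $G(f-\phi)$ is what is saved by the exchanges
described in the introduction.

\begin{lem}\label{propJ}
For $f,\beta\in H^{1/2}(\Gamma_0)$ we have
\begin{gather}
J(f\vee\beta)+J(f\wedge\beta)\le J(f)+J(\beta),\label{submod}\\
J(f)\ge[\phi]^2-2m\,|\{f<\phi\}|,\label{lower}\\
J(f)\ge J(f\wedge1)+[(f-1)^+]^2,\qquad
J(f)\ge J(f\vee(-1))+[(f+1)^-]^2.\label{trunc}
\end{gather}
\end{lem}

\begin{proof}
The maps $f\mapsto f\vee\phi$ and $f\mapsto f\wedge\phi$ commute with $\vee$ and
$\wedge$. So \eqref{submod} follows by applying \eqref{lattice} to each of the
three terms of $J$.

For \eqref{lower}, let $e=f-\phi$. If $e(\theta)e(\theta')<0$, then one of the
two points lies in $\{f<\phi\}$, and
$$
2|e(\theta)e(\theta')|\le\tfrac12(e(\theta)-e(\theta'))^2
\le(f(\theta)-f(\theta'))^2+(\phi(\theta)-\phi(\theta'))^2 .
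$$
Moreover, for every $\theta$, Fej\'er's integral gives
$$
\int(\phi(\theta)-\phi(\theta'))^2k\,\dd\theta'
\le\frac1{2\pi}\int_0^{2\pi}\frac{\sin^2(ms/2)}{\sin^2(s/2)}\,\dd s=m .
$$
Hence $G(e)\le[f]^2+2m|\{f<\phi\}|$, and \eqref{lower} follows from
\eqref{defJ}.

Finally, $f\wedge1$ and $(f-1)^+$ are nondecreasing functions of $f$ whose sum
is $f$. So $[f]^2\ge[f\wedge1]^2+[(f-1)^+]^2$. Since $\phi\le1$, replacing $f$
by $f\wedge1$ truncates $f\vee\phi$ and does not change $f\wedge\phi$. This
proves the first inequality in \eqref{trunc}. The second is proved in the same
way.
\end{proof}

Let $N$ be a positive integer with $3N\le m$. An \emph{$N$-arc} is an arc of
$\Gamma_0$ which starts at a zero of $\phi$ and consists of $3N$ periods of
$\phi$. Its length is $6\pi N/m$. The next lemma is the pinning effect. It will
give both the stability and the genus.

\begin{lem}\label{pinning}
Let $L>0$, $N\ge18\pi(L+6\pi+2)$ and $m\ge3N$. Assume that $J(f)\le\inf J+L$.
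Then, for every $N$-arc $I$,
\begin{equation}\label{signs}
|I\cap\{f<\phi\}|\ge\frac1m,\qquad |I\cap\{f>\phi\}|\ge\frac1m .
\end{equation}
Moreover
\begin{equation}\label{pinned}
\int_{\Gamma_0}\big((|f|-1)^+\big)^2\,\dd\theta\le\frac{288\pi^3N^2L}{m}.
\end{equation}
\end{lem}

\begin{proof}
Let $\beta$ be equal to $1$ outside $I$, to $0$ on the middle third of $I$, and
affine on the two other thirds. By \eqref{kernel},
$$
[\beta]^2\le4|I|\int_0^\infty\min\Big(1,\frac{9s^2}{|I|^2}\Big)
\frac{\pi}{8s^2}\,\dd s=3\pi .
$$
On the middle third, $\beta-\phi=-\phi$. Each of its $N$ periods contains an arc
where $\phi\ge\frac12$ and an arc where $\phi\le-\frac12$, both of length
$2\pi/(3m)$. For two points in one period, $k\ge m^2/(8\pi^3)$. Hence
$G(\beta-\phi)\ge N/(18\pi)$, and
$$
J(\beta)\le[\phi]^2+6\pi-\frac N{18\pi}\le[\phi]^2-L-2 .
$$
Since $J(f\wedge\beta)\ge J(f)-L$, inequality \eqref{submod} gives
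$J(f\vee\beta)\le[\phi]^2-2$. By \eqref{lower}, the set $\{f\vee\beta<\phi\}$
has measure at least $1/m$. It is contained in $I\cap\{f<\phi\}$, and this
proves the first inequality in \eqref{signs}. The same argument applied to $-f$
and $-\phi$ proves the second.

Let $\zeta=(f-1)^+$. By \eqref{trunc}, $[\zeta]^2\le L$. The function $\zeta$
vanishes on $I\cap\{f<\phi\}$, so
$$
\frac1m\int_I\zeta^2\le\iint_{I\times I}(\zeta(\theta)-\zeta(\theta'))^2
\le2\pi|I|^2\iint_{I\times I}(\zeta(\theta)-\zeta(\theta'))^2k .
$$
Cover $\Gamma_0$ by consecutive $N$-arcs so that almost every point lies in at
most two of them. Summing, we get $\int\zeta^2\le144\pi^3N^2L/m$. The same bound
holds for $(f+1)^-$, and \eqref{pinned} follows.
\end{proof}

\subsection{The limit problem}

Let $\cA$ be the set of all $u\in H^1(X)$ whose traces satisfy
$$
u_1=u_0\vee\phi,\qquad u_2=u_0\wedge\phi\qquad\text{on }\Gamma_0 .
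$$
We put
$$
K=6+\frac{10(1+\Lambda|X|)}{c_0},\qquad \cA_K=\{u\in\cA:\ \|u\|\le K\}.
$$
Note that $K$ does not depend on $m$. The inclusion $H^1(X)\subset L^2(X)$ and
the trace maps into $L^2(\Gamma_0)$ are compact. So $Q$ attains its minimum on
$\cA_K$.

\begin{prop}\label{well}
There are integers $N$ and $m_0\ge12N$, depending only on $H$, with the
following property. If $m\ge m_0$ and $u$ minimizes $Q$ on $\cA_K$, then
$\|u\|\le K-1$, and the trace $f$ of $u_0$ satisfies \eqref{signs} on every
$N$-arc.
\end{prop}

\begin{proof}
For $e\in H^{1/2}(\Gamma_0)$, let $h_e\in\cA$ be the harmonic function with
traces $e$, $e\vee\phi$ and $e\wedge\phi$. Its Dirichlet integral is $J(e)$. If
$|e|\le1$, then $|h_e|\le1$ and $\|h_e\|\le\sqrt{6\pi}<5$. So $h_e\in\cA_K$, and
$$
\tfrac12J(f)-K^2\le Q(u)\le Q(h_e)\le\tfrac12J(e)+\Lambda|X|^2 .
$$
By \eqref{trunc}, the infimum of $J$ over such functions $e$ is $\inf J$. Hence
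$J(f)\le\inf J+L$ with $L=2K^2+2\Lambda|X|^2$. We choose $N$ as in
Lemma~\ref{pinning}, and we get \eqref{signs}.

Let $h=h_f$. Its three traces are bounded in absolute value by $1+(|f|-1)^+$.
Harmonic extension is continuous from $L^2(\Gamma_0)$ to $L^2(S_\pm)$. So
\eqref{pinned} gives $\|h\|\le5$ if $m_0$ is large enough. Then $h\in\cA_K$ and
$Q(u)\le Q(h)$. The function $w=u-h$ belongs to $H^1_0(X)$, so
$\int_X\langle\nabla h,\nabla w\rangle=0$. By Lemma~\ref{coercive},
$$
0\ge Q(u)-Q(h)=Q(w)-2\int_Xhw+2\Lambda\int_Xh\int_Xw
\ge c_0\|w\|^2-10(1+\Lambda|X|)\|w\| .
$$
Therefore $\|u\|\le\|h\|+\|w\|\le K-1$.
\end{proof}

\section{The existence of the stable surfaces}\label{sec:exist}

We fix $m\ge m_0$. We consider a sequence of positive numbers $\epsilon\to0$ and
smooth functions $b_\epsilon$ which converge to $\cos m\theta$ in $C^1$. Let
$\Gamma_\epsilon$ be the curve of the plane $\{z=\kappa\}$ with polar equation
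$$
r=\rho+\frac\epsilon\rho\, b_\epsilon(\theta).
$$
These are the curves of Theorem~\ref{main} after the rescaling, with
$\rho^2\epsilon$ renamed $\epsilon$. We pass freely to subsequences, and
$\epsilon$ is always small enough. The letter $C$ denotes positive constants
which may depend on $H$ and $m$, but not on $\epsilon$. We put
$$
t=\log|x|,\qquad \delta=\epsilon^{1/4},\qquad A=\{x\in\R^3:\ |t|\le\delta\}.
$$
This section is devoted to the following result.

\begin{thm}\label{exist}
There is an integral current $T_\epsilon$ with boundary $\Gamma_\epsilon$ which
is a local minimizer of area for its boundary and its volume. Its support
$M_\epsilon$ is a smooth compact embedded surface in $A$ with boundary
$\Gamma_\epsilon$ and constant mean curvature $H_\epsilon=1+O(\epsilon)$. The
multiplicity is $1$ on the component which contains $\Gamma_\epsilon$, and
$\Mass(T_\epsilon)\to|X|$.
\end{thm}

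\subsection{Preliminaries}

The radial projection of $\Gamma_\epsilon$ on $S$ converges to $\Gamma_0$ in
$C^1$. We choose diffeomorphisms $\Phi_\epsilon$ of $S$ which send $\Gamma_0$ to
this projection, preserve the longitude, and converge to the identity in $C^1$.
On $\R^3\setminus\{0\}$ we use the coordinates $(t,\omega)\in\R\times S$ given
by $x=e^t\Phi_\epsilon(\omega)$. The Euclidean metric is
$e^{2t}(\dd t^2+g_\epsilon)$, where $g_\epsilon$ is the pull-back of the round
metric. For a given $\epsilon$, areas and gradients on $S$ refer to
$g_\epsilon$. Since $g_\epsilon$ converges uniformly to the round metric, this
has no effect on the limits below.

In these coordinates $\Gamma_\epsilon$ is a graph $t=\phi_\epsilon$ over
$\Gamma_0$, and $\phi_\epsilon/\epsilon\to\phi$ in $C^1$. Using a cut-off
function of the latitude, we extend $\phi$ and $\phi_\epsilon$ smoothly to $S$
so that this convergence holds on $S$. Graphs are oriented by the normal which
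points towards increasing $t$. We orient $\Gamma_\epsilon$ as the boundary of
the graph of $\phi_\epsilon$ over $S_+$.

Let $\cC$ be the set of integral currents $T$ such that
$$
\partial T=\Gamma_\epsilon,\qquad \spt T\subset A,\qquad
\omega_\#T=S_-+2S_+ .
$$
Let $\sigma$ be the pull-back by $\omega$ of the area form of $S$. On a surface,
$e^{2t}\sigma$ is $\langle\nu,x/|x|\rangle$ times the area form. So
$$
\Mass(T)=\cE(T)+T(e^{2t}\sigma),\qquad \Vol(T)=\tfrac13T(e^{3t}\sigma),
$$
where
$$
\cE(T)=\int\Big(1-\Big\langle\nu,\frac x{|x|}\Big\rangle\Big)\,\dd\|T\|\ \ge0 .
$$
The number $V_0=\frac13T(\sigma)$ is the same for all $T\in\cC$. We put
\begin{align*}
V(T)&=\Vol(T)-V_0=T\big(\tfrac13(e^{3t}-1)\sigma\big),\\
P(T)&=T(p(t)\sigma),\qquad
p(t)=\tfrac13+\tfrac23e^{3t}-e^{2t}=t^2+O(t^3),
\end{align*}
and we consider the functional
\begin{equation}\label{defF}
\cF(T)=\Mass(T)-2\Vol(T)+\Lambda V(T)^2-V_0=\cE(T)-P(T)+\Lambda V(T)^2 .
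\end{equation}
We minimize it on
$$
\cC_K=\{T\in\cC:\ P(T)\le K^2\epsilon^2\}.
$$

\begin{lem}\label{upper}
The functional $\cF$ has a minimizer $T_\epsilon$ on $\cC_K$, and
$$
\limsup_{\epsilon\to0}\epsilon^{-2}\cF(T_\epsilon)\le\min_{\cA_K}Q .
$$
\end{lem}

\begin{proof}
Let $u\in\cA$ be Lipschitz with $\|u\|<K$. Let $T$ be the sum of the three
graphs $t=\phi_\epsilon+\epsilon(u_j-\phi)$. At each point of $\Gamma_0$, the
unordered pairs $\{u_1,u_2\}$ and $\{u_0,\phi\}$ are equal. So
$\partial T=\Gamma_\epsilon$ and $T\in\cC$. For a graph $t=w$, the value of
$\cE$ is $\int e^{2w}(\sqrt{1+|\nabla w|^2}-1)$. Hence
$\epsilon^{-2}P(T)\to\|u\|^2$ and $\epsilon^{-2}\cF(T)\to Q(u)$. In particular
$T\in\cC_K$.

Lipschitz functions are dense in $\cA$ for the $H^1$ norm. Indeed, given
$u\in\cA$, extend $u_0$ to $\bar u\in H^1(S)$. Then $u_1=(\bar u\vee\phi)+w_1$
and $u_2=(\bar u\wedge\phi)+w_2$ with $w_1,w_2\in H^1_0(S_+)$. It is enough to
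approximate $\bar u$ by smooth functions, and $w_1,w_2$ by smooth functions with
compact support. By Proposition~\ref{well}, a minimizer of $Q$ on $\cA_K$ has
norm less than $K$. So the upper bound holds for the infimum of $\cF$.

Finally, for a fixed $\epsilon$, a minimizing sequence has bounded mass. Under
weak convergence, $\cC_K$ is closed, $\Vol$ is continuous and $\Mass$ is lower
semicontinuous. The compactness theorem of Federer and Fleming gives a
minimizer.
\end{proof}

From \eqref{defF} and the definition of $\cC_K$, we get
\begin{equation}\label{small}
\cE(T_\epsilon)\le C\epsilon^2,\qquad |V(T_\epsilon)|\le C\epsilon .
\end{equation}

\subsection{Asymptotic behaviour of $T_\epsilon$}

For an open set $\Omega\subset S$ and $v\in BV(\Omega)$, we write
$$
E(v,\Omega)=\int_\Omega\sqrt{1+|Dv|^2}-|\Omega| .
$$

\begin{lem}\label{compact}
Let $\Omega$ be $S$, $S_+$ or $S_-$. Let $v_\epsilon\in BV(\Omega)$ satisfy
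$E(v_\epsilon,\Omega)+\int_\Omega v_\epsilon^2\le C\epsilon^2$. Then a
subsequence of $v_\epsilon/\epsilon$ converges in $L^2$ to some
$u\in H^1(\Omega)$, and along it
$$
\frac12\int_\Omega|\nabla u|^2\le\liminf\epsilon^{-2}E(v_\epsilon,\Omega).
$$
\end{lem}

\begin{proof}
Write $Dv_\epsilon=a_\epsilon+\mu_\epsilon$, where $a_\epsilon$ is the
absolutely continuous part restricted to the set where its norm is at most
$\sqrt\epsilon$. We have $\sqrt{1+s^2}-1\ge s^2/(2+\epsilon)$ for
$s\le\sqrt\epsilon$, and $\sqrt{1+s^2}-1\ge s\sqrt\epsilon/3$ for
$s\ge\sqrt\epsilon$. Hence
$$
\int_\Omega|a_\epsilon|^2\le(2+\epsilon)E(v_\epsilon,\Omega),\qquad
|\mu_\epsilon|(\Omega)\le C\epsilon^{3/2}.
$$
Given a small $\ell>0$, cut $\Omega$ into finitely many pieces which are
uniformly bi-Lipschitz to squares of side $\ell$. Let $\bar v_\epsilon$ be equal
on each piece to the mean of $v_\epsilon$. In dimension $2$, the
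Sobolev--Poincar\'e inequality bounds the $L^2$ norm of
$v_\epsilon-\bar v_\epsilon$ on a piece by $C$ times the total variation of
$v_\epsilon$ on it. Summing the squares, we get
$$
\|v_\epsilon-\bar v_\epsilon\|_{L^2}
\le C\ell\|a_\epsilon\|_{L^2}+C|\mu_\epsilon|(\Omega)
\le C\epsilon(\ell+\sqrt\epsilon).
$$
The functions $\bar v_\epsilon/\epsilon$ are bounded in a space of finite
dimension, and $\ell$ is arbitrary. So a subsequence of $v_\epsilon/\epsilon$
has a limit $u$ in $L^2$. Since $\mu_\epsilon/\epsilon\to0$, the gradient of $u$
is the weak $L^2$ limit of $a_\epsilon/\epsilon$. This gives the inequality.
\end{proof}

We now define three height functions for $T_\epsilon$. Adding to $T_\epsilon$
the graph of $\phi_\epsilon$ over $S_-$, we get a cycle $\partial\chi$. The
function $\chi$ is equal to $2$ for $t<-\delta$ and to $0$ for $t>\delta$. Put
$\chi'=\chi-\mathbf 1_{\{t<\phi_\epsilon\}}$. Then $T_\epsilon=\partial\chi$
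over $S_+$, and $T_\epsilon=\partial\chi'$ over $S_-$. Let
$$
U_0=\{\chi'\ge1\},\qquad U_1=\{\chi\ge1\},\qquad U_2=\{\chi\ge2\},
$$
and, for $\omega\in S$,
$$
v_j(\omega)=-\delta+\int_{-\delta}^{\delta}\mathbf 1_{U_j}(t,\omega)\,\dd t .
$$
We denote by $v$ the function on $X$ made of $v_0$ on $S_-$ and $v_1,v_2$ on
$S_+$.

\begin{prop}\label{limit}
Along a subsequence, $v/\epsilon$ converges in $L^2(X)$ to a minimizer $u$ of
$Q$ on $\cA_K$. Moreover
\begin{equation}\label{slack}
P(T_\epsilon)\le(K^2-1)\epsilon^2,\qquad
\int t^2\,\dd\|T_\epsilon\|\le C\epsilon^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $\Mass_0$ be the mass for the product metric $\dd t^2+g_\epsilon$. We have
\begin{equation}\label{product}
\Mass_0(T_\epsilon)-|S_-|-2|S_+|=\Mass_0(T_\epsilon)-T_\epsilon(\sigma)
\le e^{2\delta}\cE(T_\epsilon)\le C\epsilon^2 .
\end{equation}
In this metric, the perimeter of $U_j$ over an open set $\Omega$ is at least
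$\int_\Omega\sqrt{1+|Dv_j|^2}$. This classical inequality is obtained by testing
the perimeter with vector fields that do not depend on $t$ in $A$; see
\cite[Chapter~14]{Gi}. By the coarea formula, the mass of $\partial\chi$ over
$\Omega$ is the sum of the perimeters of the sets $\{\chi\ge j\}$,
$j\in\mathbb Z$. The same holds for $\chi'$. Hence
\begin{equation}\label{three}
E(v_0,S_-)+E(v_1,S_+)+E(v_2,S_+)\le e^{2\delta}\cE(T_\epsilon).
\end{equation}
The graph of $\phi_\epsilon$ over $S_-$ has product area $|S_-|+O(\epsilon^2)$.
So the same argument over the whole sphere gives
\begin{equation}\label{whole}
E(v_1,S)+E(v_2,S)\le C\epsilon^2 .
\end{equation}

For almost every $\omega$, the slice of $T_\epsilon$ by the line
$\R\times\{\omega\}$ is a finite sum of points with signs. They are the jumps of
$\chi$ over $S_+$ and of $\chi'$ over $S_-$. Let $n(\omega)$ be their number,
counted with multiplicity. Their algebraic number $n_0(\omega)$ is $2$ on $S_+$
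and $1$ on $S_-$. Since $\int_Sn\le\Mass_0(T_\epsilon)$, \eqref{product} gives
$\int_S(n-n_0)\le C\epsilon^2$. On the set $Z=\{n>n_0\}$ we have $n-n_0\ge2$, so
$$
|Z|\le\int_Zn\le C\epsilon^2 .
$$
On $S_+\setminus Z$ the slice consists of the points $v_1$ and $v_2$. On
$S_-\setminus Z$ it is the point $v_0$, and
\begin{equation}\label{maxmin}
v_1=v_0\vee\phi_\epsilon,\qquad v_2=v_0\wedge\phi_\epsilon
\qquad\text{on }S_-\setminus Z .
\end{equation}
It follows that, for every smooth function $F$,
\begin{equation}\label{moments}
\Big|T_\epsilon(F(t)\sigma)-\int_XF(v)\Big|
\le C\epsilon^2\sup_{|t|\le\delta}|F| .
\end{equation}

With $F=p$, we get $\|v\|^2\le(K^2+o(1))\epsilon^2$. By \eqref{maxmin} and
$|v_j|\le\delta$, the norms of $v_1$ and $v_2$ in $L^2(S)$ are also
$O(\epsilon)$. We apply Lemma~\ref{compact} to $v_0$ on $S_-$ and, thanks to
\eqref{whole}, to $v_1$ and $v_2$ on $S$. We get limits $u_0\in H^1(S_-)$ and
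$u_1,u_2\in H^1(S)$. By \eqref{maxmin}, $u_1=u_0\vee\phi$ and
$u_2=u_0\wedge\phi$ on $S_-$. A function in $H^1(S)$ has the same trace on both
sides of $\Gamma_0$. So the limit $u$ of $v/\epsilon$ on $X$ belongs to $\cA_K$.

By \eqref{moments}, $\epsilon^{-2}P(T_\epsilon)\to\|u\|^2$ and
$\epsilon^{-1}V(T_\epsilon)\to\int_Xu$. With \eqref{three} and
Lemma~\ref{compact}, this gives
$Q(u)\le\liminf\epsilon^{-2}\cF(T_\epsilon)$. By Lemma~\ref{upper}, $u$ is a
minimizer. Then $\|u\|\le K-1$ by Proposition~\ref{well}, which proves the first
inequality in \eqref{slack}. The second follows from \eqref{small},
\eqref{moments} and
$$
\int t^2\,\dd\|T_\epsilon\|
\le\delta^2\cE(T_\epsilon)+T_\epsilon(t^2e^{2t}\sigma).\qedhere
$$
\end{proof}

So the constraint on $P$ is not active. We show that the constraint on the
support is not active either.

\begin{lem}\label{inside}
The support of $T_\epsilon$ is contained in $\{|t|<\delta/2\}$.
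\end{lem}

\begin{proof}
Assume that $x\in\spt T_\epsilon$ and $|t(x)|\ge\delta/2$. Let
$r=\epsilon^{2/3}$, which is much smaller than $\delta$. Let $B_s$ be the ball
with centre $x$ and radius $s$, and put $a(s)=\|T_\epsilon\|(B_s)>0$. On
$B_{2r}$ we have $\delta/4\le|t|\le2\delta$, so this ball does not meet
$\Gamma_\epsilon$. We claim that $a(r)\ge r^2/C$. We may assume that
$a(r)\le r^2$.

Let $T^s$ be the restriction of $T_\epsilon$ to $B_s$. For almost every $s<r$,
the mass of $\partial T^s$ is at most $a'(s)$. The isoperimetric inequality
gives a current $Y$ in $\overline{B_s}$ with $\partial Y=\partial T^s$ and
$\Mass(Y)\le Ca'(s)^2$. After projecting $Y$ radially onto $A$, we can assume
that it lies in $A\cap B_{2r}$, with a larger $C$.

Suppose that $\Mass(Y)\le a(s)/2$. Then $Y-T^s=\partial R$, where $R$ is
supported in $B_{2r}$ and
$$
\int|R|\le Ca(s)^{3/2}\le Cr^3=C\epsilon^2 .
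$$
Since $|p'|\le C\delta$ on $B_{2r}$, Stokes' theorem gives
$|P(\partial R)|\le C\delta\epsilon^2$. So $T_\epsilon+\partial R$ belongs to
$\cC_K$, by \eqref{slack}. But
$$
\cF(T_\epsilon+\partial R)-\cF(T_\epsilon)\le-\tfrac12a(s)+Ca(s)^{3/2}<0,
$$
which is impossible. Hence $a(s)\le Ca'(s)^2$ for almost every $s<r$, and the
claim follows by integration.

The claim gives
$\int t^2\,\dd\|T_\epsilon\|\ge\delta^2r^2/C=\epsilon^{11/6}/C$. This
contradicts \eqref{slack}.
\end{proof}

\subsection{End of the proof of Theorem \ref{exist}}

By \eqref{slack}, for each $\epsilon$ there is $\tau>0$ such that
\begin{equation}\label{locmin}
\cF(T_\epsilon)\le\cF(T_\epsilon+\partial R)\quad\text{whenever }
\spt R\subset A\text{ and }\int|R|\le\tau .
\end{equation}
By Lemma~\ref{inside}, $A$ is a neighbourhood of $M_\epsilon=\spt T_\epsilon$.
If $\int R=0$, the change in $\cF$ is the change in mass. So $T_\epsilon$ is a
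local minimizer of area for its boundary and its volume. By \eqref{product},
$\Mass(T_\epsilon)\to|X|$. It remains to prove the regularity.

The first variation of $\cF$ shows that, away from $\Gamma_\epsilon$, the
current $T_\epsilon$ is stationary for
$$
\cF_0=\Mass-2H_\epsilon\Vol,\qquad
H_\epsilon=1-\Lambda V(T_\epsilon)=1+O(\epsilon).
$$
In particular, the associated varifold has bounded mean curvature there. Over
$S_-$ it converges to $S_-$ with multiplicity one, by \eqref{small}. We apply
Allard's theorem \cite[\S24]{Si} and elliptic regularity. They show that, over
any fixed compact subset of $S_-$, the current $T_\epsilon$ is a smooth graph
with multiplicity one which converges smoothly to the sphere.

We use this graph to remove the volume constraint. Since $\lambda_1(S_-)<2$,
there is a smooth function $\xi\ge0$ with compact support in $S_-$ such that
$\int|\nabla\xi|^2-2\xi^2<0$. Move the graph with normal speed $\xi$. The first
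variation of the volume is positive. The first variation of $\cF_0$ is zero, and
its second variation is negative for small $\epsilon$. So we get currents $T(s)$
for small $|s|$, which differ from $T_\epsilon$ only near the support of $\xi$,
and such that
\begin{equation}\label{compensate}
\Vol(T(s))=\Vol(T_\epsilon)+s,\qquad \cF_0(T(s))\le\cF_0(T_\epsilon).
\end{equation}

Now fix $\epsilon$. Let $x\in M_\epsilon$ be a point which is not over the
support of $\xi$, and let $B$ be a ball with centre $x$ and small radius $r$. We
check \eqref{Hmin} with $H=H_\epsilon$. Let $R$ be supported in $B$. Let $a$ and
$\tilde a$ be the masses in $B$ of $T_\epsilon$ and $T_\epsilon+\partial R$. The
Poincar\'e inequality gives $\int|R|\le r(a+\tilde a)$.

If $\tilde a\ge2a$, then $2H_\epsilon\int|R|\le\tilde a-a$ for small $r$, and
\eqref{Hmin} holds. Otherwise $\int|R|\le3r\Mass(T_\epsilon)$, which is as small
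as we wish. Take $s=-\int R$. The current $T(s)+\partial R$ has the same volume
as $T_\epsilon$, and the two modifications have disjoint supports. By
\eqref{locmin} and \eqref{compensate},
$$
0\le\cF_0(T(s)+\partial R)-\cF_0(T_\epsilon)
\le\cF_0(T_\epsilon+\partial R)-\cF_0(T_\epsilon).
$$
This is \eqref{Hmin}.

So the theorem of Duzaar and Steffen applies at every point which was not
already known to be regular. Each of its two boundary cases holds on an open
subset of $\Gamma_\epsilon$, so one of them holds on the whole curve. In the
second case, $M_\epsilon$ is a closed embedded $C^{1,\alpha}$ surface. It has
mean curvature $H_\epsilon$, for the same orientation, on both sides of
$\Gamma_\epsilon$. It is then a weak solution of the equation across
$\Gamma_\epsilon$, hence smooth. By Alexandrov's theorem, its components are
round spheres. The plane curve $\Gamma_\epsilon$ is then a circle, which is
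false since $b_\epsilon\to\cos m\theta$ and $m\ge2$.

Therefore the first case holds. The surface $M_\epsilon$ is embedded with
boundary $\Gamma_\epsilon$, and it is smooth up to the boundary by elliptic
regularity. The multiplicity is constant on each component, and it is $1$ near
$\Gamma_\epsilon$. Theorem~\ref{exist} is proved.\qed

\section{The genus of the stable surfaces}\label{sec:genus}

We keep the notation of the previous section, and $N$ is the integer given by
Proposition~\ref{well}.

\begin{thm}\label{genus}
For small $\epsilon$, the surface $M_\epsilon$ is connected and its genus is at
least $\lfloor m/(12N)\rfloor$.
\end{thm}

\subsection{Preliminaries}

Away from the wire, the surface has three sheets.

\begin{lem}\label{sheets}
Let $D_-\subset S_-$ and $D_+\subset S_+$ be closed caps. For small $\epsilon$,
the part of $M_\epsilon$ over $D_-$ is the smooth graph of $v_0$. The part over
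$D_+$ is the union of the smooth graphs of $v_1$ and $v_2$, which are disjoint.
On these caps, $v_j/\epsilon\to u_j$ uniformly.
\end{lem}

\begin{proof}
We have already described $M_\epsilon$ over $D_-$. Over $S_+$, the function
$\chi$ is locally constant outside the smooth surface $M_\epsilon$. So the
boundary of each set $\{\chi\ge j\}$ is a union of components of
$M_\epsilon\cap(\R\times S_+)$, and its mean curvature is $\pm H_\epsilon$.

Let $\Omega\subset S_+$ be open. The sum of the product areas of these
boundaries over $\Omega$ is at most $2|\Omega|+C\epsilon^2$. For $j=1$ and
$j=2$, the area is at least $|\Omega|$. So the other boundaries have area
$O(\epsilon^2)$. By the monotonicity formula, they are empty over any fixed
compact subset of $S_+$. Each of $\partial U_1$ and $\partial U_2$ converges to
$S_+$ with multiplicity one. By Allard's theorem, over compact subsets they are
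smooth graphs which converge smoothly to the sphere. These graphs are those of
$v_1$ and $v_2$.

With $W=\sqrt{1+|\nabla v_j|^2}$, each of the three functions satisfies
$$
\Div\frac{\nabla v_j}{W}=2\Big(\frac1W-1\Big)-2H_\epsilon(e^{v_j}-1)
+2(1-H_\epsilon).
$$
We read this as a linear elliptic equation with bounded coefficients and a
source term of order $\epsilon$. Since $\|v\|\le C\epsilon$, interior estimates
show that $v_j/\epsilon$ is locally bounded in a H\"older norm. So the
convergence to $u_j$ is locally uniform.

Finally, since $M_\epsilon$ is embedded, the two graphs over a cap are either
disjoint or equal. By \eqref{signs}, $u_1$ and $u_2$ have different traces. So
the graphs are distinct over a large enough cap containing $D_+$, and hence
disjoint.
\end{proof}

\subsection{Asymptotic behaviour along the meridians}

For small $s>0$, let $\Omega_s$ be the closed band of points of $S$ at round
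distance at most $s$ from $\Gamma_0$. We apply Lemma~\ref{sheets} to caps
slightly larger than the two components of $S\setminus\Omega_s$. The closure of
the part of $M_\epsilon$ over $S\setminus\Omega_s$ consists of three disjoint
disks $\Delta_0,\Delta_1,\Delta_2$, where $\Delta_j$ lies in the graph of $v_j$.
Let $x_j(\theta)$ be the point of $\partial\Delta_j$ with longitude $\theta$,
and let $x_*(\theta)$ be the point of $\Gamma_\epsilon$ with longitude $\theta$.

Let $\gamma(\theta)$ be the set of points of $M_\epsilon$ over $\Omega_s$ with
longitude $\theta$. By Sard's theorem, for almost every $\theta$ it is a compact
$1$-manifold whose boundary is $\{x_0,x_1,x_2,x_*\}$. So it consists of two
arcs, and possibly of some closed curves. The next lemma determines how these
arcs pair the four points. Let $I_1,\dots,I_\ell$ be consecutive $N$-arcs, where
$\ell=\lfloor m/(3N)\rfloor\ge4$.

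\begin{lem}\label{pairing}
Fix $s$ small enough. For small $\epsilon$, there are longitudes $\theta_i$
interior to $I_i$, for $1\le i\le\ell$, such that:
\begin{enumerate}
\item if $i$ is odd, the arcs of $\gamma(\theta_i)$ join $x_0$ to $x_1$ and
$x_*$ to $x_2$;
\item if $i$ is even, they join $x_0$ to $x_2$ and $x_*$ to $x_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f$ be the trace of $u_0$. By Propositions~\ref{well} and \ref{limit}, there
is $\eta>0$ such that all the sets $I_i\cap\{f>\phi+\eta\}$ and
$I_i\cap\{f<\phi-\eta\}$ have measure larger than $\eta$.

We first bound the variation of $t$ along $\gamma(\theta)$. Over $\Omega_s$, the
norm of $\dd t\wedge\dd\theta$ on $M_\epsilon$ is at most $C$ times the
component of $\nu$ orthogonal to $x$. The square of this component is at most
$2(1-\langle\nu,x/|x|\rangle)$. The area of $M_\epsilon$ over $\Omega_s$ is at
most $C(s+\epsilon^2)$. So the coarea formula, the Cauchy--Schwarz inequality
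and \eqref{small} give
\begin{equation}\label{variation}
\int_0^{2\pi}\Big(\int_{\gamma(\theta)}|\dd t|\Big)\dd\theta
\le C\sqrt{\cE(T_\epsilon)}\sqrt{s+\epsilon^2}
\le C\epsilon\sqrt{s+\epsilon^2},
\end{equation}
where $C$ does not depend on $s$.

Put $f_0=f$, $f_1=f\vee\phi$ and $f_2=f\wedge\phi$. As $s\to0$, the restriction
of $u_j$ to the corresponding boundary circle of $\Omega_s$ converges to $f_j$
in $L^2(\dd\theta)$. We choose $s$ small, and then $\epsilon$ small. By
Lemma~\ref{sheets} and \eqref{variation}, outside a set of longitudes of measure
less than $\eta$ we have
$$
\int_{\gamma(\theta)}|\dd t|\le\frac{\eta\epsilon}4,\qquad
|t(x_j)-\epsilon f_j(\theta)|\le\frac{\eta\epsilon}4,\qquad
|t(x_*)-\epsilon\phi(\theta)|\le\frac{\eta\epsilon}4 .
$$

For $i$ odd, choose such a longitude $\theta_i$ interior to $I_i$, regular in
the sense of Sard, and with $f(\theta_i)>\phi(\theta_i)+\eta$. There
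$f_0=f_1=f$ and $f_2=\phi$. So $t(x_0)$ exceeds both $t(x_2)$ and $t(x_*)$ by at
least $\eta\epsilon/2$. The arc which starts at $x_0$ must therefore end at
$x_1$, and the other arc joins $x_*$ to $x_2$. For $i$ even, choose $\theta_i$
with $f(\theta_i)<\phi(\theta_i)-\eta$. Then $f_0=f_2=f$ and $f_1=\phi$, and we
conclude in the same way.
\end{proof}

\subsection{End of the proofs of Theorems \ref{genus} and \ref{main}}

By Lemma~\ref{pairing}, the three disks and $\Gamma_\epsilon$ lie in the same
component of $M_\epsilon$. Any other component is closed and embedded. By
Alexandrov's theorem it is a sphere of radius $1/H_\epsilon$, and it lies in
$A$. Such a sphere surrounds the origin, so it contains $\Delta_0$ by
Lemma~\ref{sheets}. This is impossible. Hence $M_\epsilon$ is connected, and
$T_\epsilon$ has multiplicity one.

Let $\gamma_i$ be the arc of $\gamma(\theta_i)$ which starts on $\Delta_0$.
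These arcs are disjoint, and they meet the disks only at their end-points. They
end on $\Delta_1$ for $i$ odd and on $\Delta_2$ for $i$ even. We identify each
$\Delta_j$ with a plane disk in such a way that the longitude is the polar
angle. For $1\le k\le\lfloor\ell/4\rfloor$, we define two simple closed curves
in $M_\epsilon$:
\begin{itemize}
\item $\alpha_k$ consists of $\gamma_{4k-3}$, $\gamma_{4k-1}$ and the chords
which join their end-points in $\Delta_0$ and in $\Delta_1$;
\item $\beta_k$ consists of $\gamma_{4k-2}$, $\gamma_{4k}$ and the chords which
join their end-points in $\Delta_0$ and in $\Delta_2$.
\end{itemize}
The longitudes $\theta_1,\dots,\theta_\ell$ are in cyclic order. So $\alpha_k$
and $\beta_k$ meet at exactly one point, which lies in $\Delta_0$, and they
cross there transversally. Curves with different indices $k$ are disjoint. Thin
neighbourhoods of the sets $\alpha_k\cup\beta_k$ are therefore disjoint tori
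with one disk removed. The genus of $M_\epsilon$ is at least
$\lfloor\ell/4\rfloor=\lfloor m/(12N)\rfloor$, and Theorem~\ref{genus} is
proved.\qed

\medskip

To prove Theorem~\ref{main}, take $m_0$ from Proposition~\ref{well} and
$c=1/(24N)$. Assume that no $\epsilon_0$ works for some $m\ge m_0$ and some
$\eta>0$. Then there are sequences $\epsilon\to0$ and
$b_\epsilon\to\cos m\theta$ in $C^1$ for which the conclusion fails. Along a
subsequence, Theorems~\ref{exist} and \ref{genus} give surfaces $M_\epsilon$.
After a translation and a dilation by $1/H$, they have the four required
properties for small $\epsilon$. This contradiction proves
Theorem~\ref{main}.\qed

\begin{rem*}
For a fixed $m$, as $\epsilon\to0$, the currents $T_\epsilon$ converge to the
sphere plus a second copy of the small cap, and all the handles collapse onto
the circle. So the construction does not give a smooth stable surface bounded by
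the circle itself. It shows that a bound on the genus of such surfaces, if there
is one, cannot come from estimates that remain valid under small smooth
perturbations of the boundary.
\end{rem*}

\end{document}
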